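\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\HH}{{\bf H}}
\newcommand{\kk}{{\bf k}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cM}{{\cal M}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\begin{center}
{\LARGE\bf Replication and Genus Zero}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\footnotesize
ABSTRACT. We prove Norton's conjecture of 1984 on replicable functions. A replicable formal series, other than $q^{-1}+aq$, is the Hauptmodul of a genus zero group containing some $\Gamma_0(N)$. We allow arbitrary complex coefficients and assume nothing about convergence or about the replicates; the coefficients turn out to be rational integers. More generally, replicability at the primes congruent to $1$ modulo some integer characterizes the Hauptmoduln of groups containing some $\Gamma_1(N)$. As applications, we classify the product identities of Monster type whose exponents depend only on norm and divisibility, and we obtain a genus zero theorem for automorphisms of degree one Moonshine cohomology which are not assumed to have finite order.}
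\end{quote}

\section{Introduction}

Four lines of work lead to the problem treated here.

1) Conway and Norton \cite{CN} noticed that the Moonshine functions obey a system of identities, the replication formulas. Norton \cite{N} recast them as a property of a single formal series $f=q^{-1}+a_1q+a_2q^2+\cdots$. Define numbers $H_{m,n}$ by
\[
\frac{f(q_1)-f(q_2)}{q_1^{-1}-q_2^{-1}}=\exp\Big(-\sum_{m,n\geq1}H_{m,n}q_1^mq_2^n\Big).
\]
Then $f$ is {\it replicable} if $H_{m,n}$ depends only on $mn$ and $\gcd(m,n)$. Norton showed that such a series is determined by twelve of its coefficients. He conjectured that, apart from the series $q^{-1}+aq$, the replicable series with integer coefficients are exactly the integral Hauptmoduln of groups containing some $\Gamma_0(N)$. See \cite{G} for a survey.

2) Borcherds \cite{B} derived the replication formulas for the Moonshine module from the denominator identity of the Monster Lie algebra. Lian and Zuckerman \cite{LZ} obtained this Lie algebra as the degree one Moonshine cohomology of the lattice $II_{1,1}$, and hoped that their construction would help explain the Conway-Norton conjectures. In their language, replicability reflects the fact that the cohomology attached to a nonzero lattice vector depends only on its norm.

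3) Cummins and Norton \cite{CuN} proved one half of Norton's conjecture: the Hauptmoduln in question are replicable. Cummins \cite{Cu2} enumerated them by computer and found 616.

4) The other half has been approached through modular equations. Building on work of Mahler \cite{Ma} and Kozlov \cite{K}, Cummins and Gannon \cite{CG} proved a genus zero theorem for series satisfying modular equations of all orders congruent to $1$ modulo a fixed integer. This was extended by Cummins \cite{Cu1} and Carnahan \cite{Ca}. These are the closest earlier results. They require the replicates of $f$ to be under control, as they are when $f$ is the trace of an element of a finite group. Replicability by itself leaves the replicates unknown, and so does not supply a modular equation. To our knowledge the conjecture has remained open.

The purpose of this paper is to prove it, in a stronger form. We show that {\it a replicable formal series with complex coefficients is either of the form $q^{-1}+aq$, or is a Hauptmodul with rational integer coefficients for a group containing some $\Gamma_0(N)$.}

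The idea is as follows. The norm $mn$ is preserved by the Lorentz boosts $(m,n)\mapsto(\lambda m,\lambda^{-1}n)$. These do not preserve the lattice, but when $\lambda$ is a ratio of two large primes, enough of the symmetry survives to carry a given component of the curve $f(\sigma)=f(\tau)$ to a translate of another. There are many such $\lambda$ and, locally, only finitely many components. So each component is invariant under a continuous group of boosts. It is therefore a hyperbola $(\sigma-x)(\tau-y)=-\kappa$, which is the graph of a M\"obius transformation.

The paper is arranged as follows.

In section 2 we define replicability one prime at a time and discuss the examples.

In section 3 we show that a replicable series converges in the punctured unit disc, over $\C$ and also over every $\C_p$. The $p$-adic case leads to Theorem \ref{integral}, which says that the coefficients are algebraic integers.

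In section 4 we carry out the argument with boosts, and show that the resulting M\"obius transformations form a congruence group. The general plan of first proving analyticity, and then explaining the equal values of $f$ by symmetries, is taken from \cite{K}\cite{CG}. The arguments at each stage are different.

In section 5 we deduce Norton's conjecture, Theorem \ref{norton}, from the more general Theorem \ref{general}, which also covers Hauptmoduln with irrational coefficients. We end with applications and two problems.

\section{Replicable Functions}

{\it Notations: The letters $\ell,\ell',p$ denote primes, and $v_\ell$ is the $\ell$-adic valuation. The field $\kk$ is either $\C$ or $\C_p$, with its usual absolute value. A normalized series is a formal series $f=q^{-1}+\sum_{n\geq1}a_nq^n$ over $\kk$. We put $a_{-1}=1$, $a_0=0$ and $\theta=q\,d/dq$. A complex series converging for $0<|q|<1$ is also regarded as a function of $\tau$ in the upper half plane $\HH$, by $q=e^{2\pi i\tau}$. Matrix groups are identified with their images in $PSL_2(\R)$.}

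Let $f$ be a normalized series. Its {\it Faber polynomial} $F_m$ is the unique polynomial with $F_m(f)=q^{-m}+O(q)$. Write
\begin{equation}\label{faber}
F_m(f)=q^{-m}+m\sum_{n\geq1}H_{m,n}q^n.
\end{equation}
Thus $H_{1,n}=a_n$. One finds $F_m$ by removing the polar and constant terms of $f^m$ one at a time. Hence $F_m$ has coefficients in $\Z[a_1,a_2,\dots]$, and $mH_{m,n}$ is a polynomial with integer coefficients in the $a_j$. It is homogeneous of weight $m+n$ when $a_j$ has weight $j+1$. The $H_{m,n}$ are the classical Grunsky coefficients \cite{P}, with generating function
\begin{equation}\label{denom}
E:=\frac{f(q_1)-f(q_2)}{q_1^{-1}-q_2^{-1}}
=1-\sum_{m,n\geq1}a_{m+n-1}q_1^mq_2^n
=\exp\Big(-\sum_{m,n\geq1}H_{m,n}q_1^mq_2^n\Big).
\end{equation}
In particular $H_{m,n}=H_{n,m}$.

\begin{dfn}
A normalized series is $\ell$-replicable if
\[
H_{\ell^im,\ell^jn}=H_{\ell^jm,\ell^in}
\]
for all $i,j\geq0$ and all $m,n$ prime to $\ell$. It is replicable if it is $\ell$-replicable for every $\ell$. It is a fiction if it has the form $q^{-1}+aq$.
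\end{dfn}

Two pairs $(m,n)$ have the same product and gcd exactly when they have the same unordered pair $\{v_\ell(m),v_\ell(n)\}$ for every $\ell$. So this agrees with Norton's definition. All three notions are preserved by field isomorphisms applied to the coefficients.

\begin{lem}\label{ritt}
Suppose $f$ is not a fiction. Then for all but finitely many $\ell$ there is an $m_0$ prime to $\ell$ with $H_{m_0,\ell}\neq0$.
\end{lem}
Proof: If there is no such $m_0$, then $F_\ell(f)=g(q^\ell)$ for a normalized series $g$. It follows that $F_{\ell n}=P\circ F_\ell$, where $P$ is the $n$th Faber polynomial of $g$. Suppose this happens for infinitely many primes, and let $\ell<\ell'$ be two of them. Then $P\circ F_\ell=Q\circ F_{\ell'}$ with $\deg P=\ell'$ and $\deg Q=\ell$.

Ritt's second theorem \cite{R} says that in such an identity, the inner polynomial of smaller degree is $z^\ell$ or the Chebyshev polynomial, up to composition with linear polynomials on both sides. As $F_\ell$ is monic with no term in $z^{\ell-1}$, there is a fiction $f_0=q^{-1}+aq$ with $F_\ell(f_0)=q^{-\ell}+{\rm const}+a^\ell q^\ell$. Then
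\[
(f-f_0)(\ell q^{1-\ell}+\cdots)=F_\ell(f)-F_\ell(f_0)=O(1),
\]
so $a_2=\cdots=a_{\ell-2}=0$. Since $\ell$ can be arbitrarily large, $f$ is a fiction. $\Box$

\subsection{Examples}

A fiction has $E=1-aq_1q_2$. So $H_{m,n}=0$ for $m\neq n$, and every fiction is replicable.

Let $\Gamma\subset PSL_2(\R)$ be a discrete group containing some $\Gamma_1(N)$. The index is then finite, and $\Gamma$ lies in the commensurator $PGL_2^+(\Q)$. We call a normalized series $f$ a {\it Hauptmodul} for $\Gamma$ if it converges on $\HH$ and induces an isomorphism from the compactification of $\Gamma\backslash\HH$ to the Riemann sphere. The translations in $\Gamma$ are then exactly the integer ones. The next statement is the familiar computation with Hecke operators (compare \cite{CuN}\cite{Cu1}).

\begin{pro}\label{easy}
If $f$ is such a Hauptmodul, there is a $K$ such that $f$ is $\ell$-replicable for all $\ell\equiv1\bmod K$.
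\end{pro}
Proof: Represent a finite set of generators of $\Gamma$ by integer matrices $\gamma$, and let $K$ be divisible by every $N\det\gamma$. Let $\ell\equiv1\bmod K$, let $g$ be a $\Gamma$-invariant function, and put
\begin{equation}\label{hecke}
T_\ell g(\tau)=g(\ell\tau)+\sum_{b=0}^{\ell-1}g\Big(\frac{\tau+b}{\ell}\Big).
\end{equation}
The integer matrices of determinant $\ell$ fall into $\ell+1$ cosets $SL_2(\Z)\alpha$, distinguished by the kernel of $\alpha$ modulo $\ell$. We have $T_\ell g=\sum g\circ\alpha$ for any representatives $\alpha\equiv1\bmod N$. Choose them with $\alpha\equiv1\bmod K$. Then the $\gamma^{-1}\alpha\gamma$ are again representatives congruent to $1$ modulo $N$. So $T_\ell g$ is $\Gamma$-invariant.

If $w\in\Z^2$ is primitive, then $\alpha w$ or $\alpha w/\ell$ is primitive, and it is congruent to $w$ modulo $N$. So each $\alpha$ preserves the $\Gamma$-class of every cusp. Hence $T_\ell F_m(f)$ has poles only at $\Gamma\infty$, and is a polynomial in $f$. Its principal part shows that it equals $F_{\ell m}(f)+\ell F_{m/\ell}(f)$, where terms with a fractional index are zero. Comparing coefficients gives
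\[
H_{m,\ell n}+\ell^{-1}H_{m,n/\ell}=H_{\ell m,n}+\ell^{-1}H_{m/\ell,n}.
\]
For $m,n$ prime to $\ell$, induction on $i$ now yields
\[
H_{\ell^im,\ell^jn}=\sum_{e=0}^{\min(i,j)}\ell^{-e}H_{m,\ell^{i+j-2e}n},
\]
which is symmetric in $i,j$. $\Box$

\section{Convergence and Integrality}

{\it In this section and the next, $K$ is a fixed positive integer, $\cP$ is the set of primes $\ell\equiv1\bmod K$, and $f$ is a normalized series which is $\ell$-replicable for every $\ell\in\cP$ and is not a fiction.}

We use three consequences of the prime number theorem for progressions.

(P1) The sum of $1/\ell$ over $\cP$ diverges.

(P2) The least $\ell\in\cP$ not dividing $S$ is $O(\log S)$.

(P3) The ratios of elements of $\cP$ are dense in $\R_{>0}$, even after finitely many primes are removed.

Let $\rho$ be the radius of convergence of $qf$ over $\kk$. Our first lemma is a quantitative form of Norton's recursion \cite{N}.

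\begin{lem}\label{positive}
We have $\rho>0$.
\end{lem}
Proof: Given a large integer $S$, let $\ell$ be as in (P2). Choose $1\leq m\leq2\ell$ so that $n=S-m$ has $v_\ell(n)=1$. Then $\ell\nmid m$, so $H_{m,n}=H_{\ell m,n/\ell}$, and $\ell m+n/\ell\leq2\ell^2+S/2$. Thus for all $S\geq S_0$ there is a relation
\begin{equation}\label{descent}
H_{m,n}=H_{m',n'},\qquad m+n=S,\qquad m'+n'\leq3S/4.
\end{equation}
Put $\epsilon=1/100$. Choose $R$ so large that $R^{S/4}\geq3S^3$ for all $S\geq2$, and that
\begin{equation}\label{ind}
|a_{s-1}|\leq\epsilon s^{-3}R^s
\end{equation}
for $2\leq s<S_0$. Let $S\geq S_0$ and assume (\ref{ind}) for $2\leq s<S$.

By (\ref{denom}), $H_{m,n}$ is the coefficient of $q_1^mq_2^n$ in $\sum_{h\geq1}(1-E)^h/h$. Let $m+n=s\leq S$ and $h\geq2$. A contribution from $(1-E)^h$ is a product of $h$ monomials, each of degree less than $s$. One of them has degree at least $s/h$, and it is determined by the others. Since $\sum_{t\geq2}(t-1)t^{-3}\leq1$, the coefficient in $(1-E)^h$ has absolute value at most $h\cdot\epsilon(h/s)^3\cdot\epsilon^{h-1}R^s$. As $|1/h|\leq h$ in $\kk$, we get
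\[
|H_{m,n}-a_{s-1}|\leq s^{-3}R^s\sum_{h\geq2}h^5\epsilon^h\leq\tfrac12\epsilon s^{-3}R^s.
\]
Apply this to both sides of (\ref{descent}). It gives
\[
|a_{S-1}|\leq\tfrac12\epsilon S^{-3}R^S+\tfrac32\epsilon R^{3S/4}\leq\epsilon S^{-3}R^S.
\]
So (\ref{ind}) holds for all $s$. $\Box$

Suppose for the moment that $\rho<1$. Let $\cA$ be the ring of power series with radius of convergence greater than $\rho$, and let $\cM\subset\kk((q))$ be its field of fractions. Both are stable under $\theta$.

\begin{lem}\label{algebraic}
If $\rho<1$, then $f$ is algebraic over $\cM$.
\end{lem}
Proof: Choose $\ell\in\cP$ and $m_0$ as in Lemma \ref{ritt}. Let $\zeta$ be a root of unity of order $\ell^3$, and put $f_j=f(\zeta^jq)$ for $j\in\Z/\ell^3$. Call a pair $(m,r)$ admissible if $v_\ell(m)<v_\ell(r)\leq2$. For such a pair,
\begin{equation}\label{section}
\sum_j\zeta^{-jr}F_m(f_j)=\ell^3m\sum_{n\equiv r\ (\ell^3)}H_{m,n}q^n.
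\end{equation}
In this sum $H_{m,n}=H_{dm,n/d}$, where $d=\ell^{v_\ell(r)-v_\ell(m)}>1$ is independent of $n$. Since $F_{dm}(f)$ converges for $0<|q|<\rho$, the series (\ref{section}) has radius at least $\rho^{1/d}>\rho$. So it lies in $\cA$.

Let $\delta$ be a derivation of the field $\cM(f_0,f_1,\dots)$ which vanishes on $\cM$. As the characteristic is zero, it suffices to show that $\delta=0$. Write $\delta f_j=\eta_j\,\theta f_j$ with $\eta_j\in\kk((q))$, and put
\[
G_m=m^{-1}\theta F_m(f)=-q^{-m}+\sum_{n\geq1}nH_{m,n}q^n,\qquad
\hat\eta(s)=\sum_j\zeta^{-js}\eta_j.
\]
Applying $\delta$ to (\ref{section}), we find for every admissible pair that
\begin{equation}\label{linear}
\sum_j\zeta^{-jr}\eta_j\,G_m(\zeta^jq)=0.
\end{equation}

First take $r=\ell^2$ and $\ell^2\nmid m$. By (\ref{linear}), the order of $q^{-m}\hat\eta(r+m)$ at $q=0$ is bounded below independently of $m$. Letting $m$ tend to infinity in its class modulo $\ell^3$, we get $\hat\eta(r+m)=0$. Thus $\hat\eta$ is supported on the multiples of $\ell^2$, and $\eta_j$ depends only on $j$ modulo $\ell$.

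Next take $m=m_0$ and $r=\ell+t\ell^2$. Then (\ref{linear}) reads
\[
\sum_{i\bmod\ell}\zeta^{-it\ell^2}\eta_iW_i=0,\qquad
W_i=\sum_{j\equiv i\ (\ell)}\zeta^{-j\ell}G_{m_0}(\zeta^jq).
\]
This holds for all $t$, so $\eta_iW_i=0$ for all $i$. The coefficient of $q^\ell$ in $W_i$ is $\ell^3H_{m_0,\ell}\neq0$. Hence every $\eta_i$ vanishes, and $\delta=0$. $\Box$

The next step is a gap argument in the spirit of Fabry's theorem. We arrange it so that it also works over $\C_p$.

\begin{pro}\label{disc}
We have $\rho\geq1$.
\end{pro}
Proof: Suppose $\rho<1$. By Lemma \ref{algebraic}, the conjugates of $f$ over $\cM$ span a finite dimensional $\kk$-space $Y$ of Puiseux series. Choose a basis $y_1,\dots,y_s$ with distinct orders $e_1,\dots,e_s\in\Q$. The series $\theta^iy_j/y_j$ equals $e_j^i$ plus terms of positive order. By the Vandermonde determinant, there is a unique monic differential operator of order $s$ in $\theta$ which kills $Y$, and its coefficients have nonnegative order. The Galois group of the splitting field commutes with $\theta$ and preserves $Y$, so these coefficients lie in $\cM$. Clearing denominators, we obtain
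\begin{equation}\label{ode}
\sum_{i=0}^sc_i(q)\,\theta^if=0,\qquad c_i\in\cA,\qquad
Q(z):=\sum_ic_i(0)z^i=\prod_j(z-e_j).
\end{equation}

Write $c_i=\sum c_{i,h}q^h$. Fix $\rho_1$ with $\rho<\rho_1<\sqrt\rho$ such that all the sums $\sum_h|c_{i,h}|\rho_1^h$ converge. Put $u_n=\max_{-1\leq j\leq n}|a_j|\rho_1^j$. Equation (\ref{ode}) says that
\[
Q(n)a_n=-\sum_{h=1}^{n+1}\sum_ic_{i,h}(n-h)^ia_{n-h}.
\]
Hence $u_n\leq w_nu_{n-1}$ for $n\geq n_1$, where $w_n\geq1$ is a constant if $\kk=\C$, and a constant multiple of $|Q(n)|^{-1}$ if $\kk=\C_p$. In both cases there is a $C_1$ with
\begin{equation}\label{square}
\sum_{n_1\leq j\leq n}(\log w_j)^2\leq C_1^2n.
\end{equation}
Indeed, let $a/b$ be a root of $Q$. For $n_1\leq j\leq n$ the integers $bj-a$ are distinct, nonzero and $O(n)$, so only $O(np^{-t})$ of them are divisible by $p^t$.

Now let $\cP_0\subset\cP$ be finite, and let $Z$ be the set of $n$ with $v_\ell(n)\neq1$ for all $\ell\in\cP_0$. Its density is
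\[
\mu=\prod_{\ell\in\cP_0}(1-\ell^{-1}+\ell^{-2}).
\]
For $n\notin Z$ we have $a_n=H_{\ell,n/\ell}$ for some $\ell\in\cP_0$. As $F_\ell(f)$ converges at radius $\rho_1^2<\rho$, the numbers $|a_n|\rho_1^n$ with $n\notin Z$ are bounded. Therefore
\[
\log u_n\leq O(1)+\sum_{j\in Z,\ n_1\leq j\leq n}\log w_j.
\]
By (\ref{square}) and the Cauchy-Schwarz inequality, $\limsup n^{-1}\log u_n\leq C_1\sqrt\mu$. The constant $C_1$ does not depend on $\cP_0$, and by (P1) we can make $\mu$ arbitrarily small. So $\rho\geq\rho_1$, a contradiction. $\Box$

\subsection{Integrality Theorem}

\begin{thm}\label{integral}
If $\kk=\C$, then all the $a_n$ are algebraic integers.
\end{thm}
\begin{thm}\label{padic}
If $\kk=\C_p$, then $|a_n|\leq1$ for all $n$.
\end{thm}
Proof: Suppose $R=\sup_{n\geq1}|a_n|^{1/(n+1)}$ exceeds $1$. By Proposition \ref{disc} the supremum is attained, and only finitely often. Let $d$ be the last index attaining it. By the remarks after (\ref{faber}),
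\begin{equation}\label{trivial}
|mH_{m,n}|\leq R^{m+n}.
\end{equation}
Take $r<1$ slightly larger than $1/R$. Then $\Lambda=|a_d|r^d=R(Rr)^d$ exceeds $R$, and it exceeds $|a_n|r^n$ for every $n\geq-1$ other than $d$. Put $\alpha=\log\Lambda$ and $\beta=-d\log r$, so that $|a_d|=e^{\alpha+\beta}$. By moving $r$ slightly we may assume $\alpha\neq\beta$.

We work in the Banach algebra of series $\sum_{n\in\Z}c_nq^n$ with $|c_n|r^n\to0$ as $|n|\to\infty$, normed by $\max|c_n|r^n$. Every $\psi$ with $\|\psi-f\|\leq R$ has the form $a_dq^du$ with $\|u-1\|<1$. So it is invertible, and $\|\psi^{-1}\|=\Lambda^{-1}$. The map $\psi\mapsto f-\sum_{n\geq1}a_n\psi^{-n}$ sends this ball to itself and contracts it by the factor $(R/\Lambda)^2$. Its fixed point $\psi=a_dq^du$ satisfies
\begin{equation}\label{psi}
f(q)=\psi+\sum_{n\geq1}a_n\psi^{-n}=f(\psi^{-1}).
\end{equation}
Substitute $\psi^{-1}$ for $q$ in (\ref{faber}). By (\ref{trivial}) and (\ref{psi}), we get $\|F_m(f)-\psi^m\|\leq R^m$. Writing $[q^j]$ for the coefficient of $q^j$, we conclude that
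\begin{align}
|mH_{m,n}|&\leq\Lambda^mr^{-n},\label{upper}\\
\big|mH_{m,dm+j}-a_d^m\,[q^j]u^m\big|&\leq|a_d|^m(Rr)^{-dm}r^{-j}.\label{approx}
\end{align}

If $u$ were constant, (\ref{psi}) would show that $f$ is a series in $q^d$ with only one term of positive degree. Then $d=1$ and $f$ would be a fiction. So $u_j=[q^j]u$ is nonzero for some $j\neq0$. Since $\|u-1\|<1$, the powers $u^{p^t}$ tend to $1$. Fix $t\geq1$ so large that $|[q^j]u^m|=|u_j|$ whenever $m\equiv1\bmod p^t$. For all large $m$ in this class, (\ref{approx}) gives
\begin{equation}\label{lower}
|H_{m,dm+j}|=|u_j|\,e^{(\alpha+\beta)m}.
\end{equation}

The function $\lambda\alpha+\lambda^{-1}\beta$ has nonzero derivative at $\lambda=1$. By (P3) there are distinct $\ell,\ell'\in\cP$, not dividing $pdj$, such that $\lambda=\ell'/\ell$ satisfies
\[
\lambda\alpha+\lambda^{-1}\beta<\alpha+\beta.
\]
Put $n=dm+j$. By the Chinese remainder theorem there are arbitrarily large $m\equiv1\bmod p^t$ with $v_\ell(m)=v_{\ell'}(n)=1$. For these we have $\ell\nmid n$ and $\ell'\nmid m$, so $H_{m,n}=H_{\lambda m,n/\lambda}$. As $\lambda m$ is prime to $p$, (\ref{upper}) bounds this by a constant times $e^{(\lambda\alpha+\lambda^{-1}\beta)m}$. This contradicts (\ref{lower}). $\Box$

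Proof of Theorem \ref{integral}: Suppose some $a_n$ is not an algebraic integer. Whether it is algebraic or transcendental, there are a prime $p$ and a field isomorphism $\iota:\C\to\C_p$ with $|\iota(a_n)|>1$. This contradicts Theorem \ref{padic} for $\iota(f)$. $\Box$

\section{The Zeros of the Denominator}

Now let $\kk=\C$. By Proposition \ref{disc}, $f$ is holomorphic on $\HH$. Likewise $E$ becomes a holomorphic function $E(\sigma,\tau)$ on $\HH^2$, through $q_1=e^{2\pi i\sigma}$ and $q_2=e^{2\pi i\tau}$. Let $D$ be its zero set. It is invariant under $\Z^2$, and it contains no point at which both imaginary parts are large. On $D$ we have $f(\sigma)=f(\tau)$. Conversely, this equation implies that $(\sigma,\tau)\in D$ or $\sigma-\tau\in\Z$.

By a {\it component} we mean an irreducible component of $D$. A compact subset of $\HH^2$ meets only finitely many components.

\begin{lem}\label{noline}
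No component lies in a line $a\sigma+b\tau=c$ with $(a,b)\in\R^2\setminus\{0\}$ and $c\in\C$.
\end{lem}
Proof: Such a component would be the whole intersection of the line with $\HH^2$, since the latter is connected. If $ab=0$, then $f$ is constant. If $ab<0$, the line has points at which both imaginary parts are large.

If $ab>0$, then $f(c'-h\tau)=f(\tau)$ on a horizontal strip, with $h>0$. Compare the frequencies of these absolutely convergent trigonometric series on a horizontal line. The only positive frequency on the left is $h$. So $h$ is an integer and $f=q^{-1}+a_hq^h$. The negative frequencies then give $h^2=1$, and $f$ is a fiction. $\Box$

\subsection{Boosts}

Let $G$ be the Lie group of maps
\[
(\sigma,\tau)\mapsto(\lambda\sigma+u,\lambda^{-1}\tau+v),\qquad\lambda>0,\quad u,v\in\R.
\]

\begin{lem}\label{flow}
Let $C$ be a component and let $G'$ be a closed subgroup of $G$. Suppose that $gC\subset D$ for infinitely many $g$ in a compact subset of $G'$. Then $C$ is invariant under a nontrivial one parameter subgroup of $G'$.
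\end{lem}
Proof: The components $gC$ all meet one compact set, so infinitely many of them coincide. The stabilizer of $C$ in $G'$ is therefore a closed subgroup which is not discrete. $\Box$

A curve invariant under a one parameter group of real translations lies in a line of the kind excluded by Lemma \ref{noline}. Hence for every component $C$, the set
\[
\Sigma_C=\{(u,v)\in(\R/\Z)^2\ :\ C+(u,v)\subset D\}
\]
is finite. Call $\ell\in\cP$ {\it good for $C$} if it divides the order of no torsion element of $\Sigma_C$. All but finitely many $\ell\in\cP$ are good for $C$.

Let $A,B$ be coprime, each equal to $1$ or to a prime in $\cP$. Let $I$ be the set of sums of subsets of $\{1/\ell:\ell\mid AB\}$. For $s\in I$, put $\varepsilon(s)=1$ or $-1$ according as the subset has even or odd size. The only integer in $I$ is $0$.

\begin{lem}\label{boost}
Suppose the primes dividing $AB$ are good for $C$. Then there are $s,s'\in I$ and $a,b\in\Z$ such that the element
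\[
(\sigma,\tau)\mapsto\Big(\frac{A\sigma+s+b}{B},\ \frac{B\tau+s'+a}{A}\Big)
\]
of $G$ carries $C$ to a component.
\end{lem}
Proof: Below, $a$ and $b$ run over $0\leq a<A$ and $0\leq b<B$. For large imaginary parts, (\ref{denom}) gives
\[
\sum_{a,b}\log E\Big(\frac{\sigma+a}{A},\frac{\tau+b}{B}\Big)
=-AB\sum_{m,n}H_{Am,Bn}\,q_1^mq_2^n.
\]
The operator $\phi(\sigma)\mapsto\sum_{s\in I}\varepsilon(s)\phi(\sigma+s)$ multiplies $q_1^m$ by $\prod_{\ell\mid AB}(1-e^{2\pi im/\ell})$. Applied in both variables, it removes all terms except those with $mn$ prime to $AB$. For the remaining terms, $H_{Am,Bn}=H_{Bm,An}$. Exponentiating and continuing analytically, we obtain an identity of meromorphic functions on $\HH^2$:
\begin{multline}\label{product}
\prod_{s,s',a,b}E\Big(\frac{\sigma+s+a}{A},\frac{\tau+s'+b}{B}\Big)^{\varepsilon(s)\varepsilon(s')}\\
=\prod_{s,s',a,b}E\Big(\frac{\sigma+s+b}{B},\frac{\tau+s'+a}{A}\Big)^{\varepsilon(s)\varepsilon(s')}.
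\end{multline}

Consider the irreducible curve $C_0=\{(A\sigma,B\tau):(\sigma,\tau)\in C\}$. A function $E(\cdot,\cdot)$ on the left vanishes along $C_0$ exactly when $((s+a)/A,(s'+b)/B)$ lies in $\Sigma_C$. The order of this element divides a power of $AB$. As the primes are good, it lies in $\Sigma_C$ only if it is zero, that is, only if $s=s'=a=b=0$. So the left side of (\ref{product}) has positive order along $C_0$. Hence one of the functions $E(\cdot,\cdot)$ on the right vanishes along $C_0$, which is the assertion. $\Box$

For $x,y\in\R$ and $\kappa>0$, let $C(x,y,\kappa)$ be the curve
\begin{equation}\label{hyperbola}
(\sigma-x)(\tau-y)=-\kappa
\end{equation}
in $\HH^2$. These curves are exactly the graphs $\sigma=\gamma\tau$ of the elements $\gamma=\mat abcd$ of $SL_2(\R)$ with $c\neq0$. The correspondence is
\begin{equation}\label{param}
x=a/c,\qquad y=-d/c,\qquad\kappa=1/c^2.
\end{equation}

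\begin{pro}\label{mobius}
Every component is one of the curves $C(x,y,\kappa)$.
\end{pro}
Proof: Let $C$ be a component. By (P3) there are infinitely many ratios $A/B\in(1,2)$ of primes good for $C$. Apply Lemma \ref{boost} to each, and use $\Z^2$ to bring the translation part into $[0,1]^2$. By Lemma \ref{flow}, $C$ is invariant under a one parameter subgroup of $G$. This subgroup does not consist of translations, so it is generated by a vector field
\[
(\sigma-x)\partial_\sigma-(\tau-y)\partial_\tau,\qquad x,y\in\R.
\]
The field is tangent to $C$, has no zero in $\HH^2$, and annihilates $(\sigma-x)(\tau-y)$. So (\ref{hyperbola}) holds on $C$ for some complex $\kappa\neq0$, with argument $\vartheta\in(-\pi,\pi)$.

The function $f(x-\kappa/(\tau-y))$ is holomorphic on the half plane $\Pi$ given by $\vartheta<\arg(\tau-y)<\vartheta+\pi$. The solutions of (\ref{hyperbola}) in $\HH^2$ are parametrized by $\tau$ in the connected sector $\Pi\cap\HH$. So they all belong to $C$, and
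\[
f(\tau)=f(x-\kappa/(\tau-y))\qquad\text{on }\Pi\cap\HH.
\]
In particular $f(\tau)\to\infty$ as $\tau\to y$ along a ray in the sector. If $\vartheta\neq0$, then $\Pi$ contains a real half line, so $f$ is bounded near a closed real interval of length one. By periodicity $f$ is bounded near the whole real axis, a contradiction. Hence $\kappa>0$. $\Box$

\subsection{Congruence Groups}

For $\kappa>0$, let $X_\kappa\subset(\R/\Z)^2$ be the set of $(x,y)$ such that $C(x,y,\kappa)\subset D$. It is finite, because $C(x,y,\kappa)$ passes through $(x+i\sqrt\kappa,\,y+i\sqrt\kappa)$.

\begin{lem}\label{twist}
There is an $M$ with $X_\kappa\subset(M^{-1}\Z/\Z)^2$. For all large $\ell\in\cP$, the automorphism $(x,y)\mapsto(\ell x,\ell^{-1}y)$ of this finite group preserves $X_\kappa$.
\end{lem}
Proof: Let $(x,y)\in X_\kappa$. For each large $\ell\in\cP$, Lemma \ref{boost} with $A=\ell$, $B=1$ gives an element $(x',y')\in X_\kappa$ with
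\begin{equation}\label{shift}
x'=\ell x+s,\qquad\ell y'=y+s'\qquad\text{in }\R/\Z,
\end{equation}
where $s,s'\in\{0,1/\ell\}$. Two different primes must give the same $x'$, so $x$ is rational. Since $D$ is symmetric, $y$ is rational too. Let $M$ be a common denominator for $X_\kappa$. If $\ell\nmid M$, then (\ref{shift}) forces $s=s'=0$. $\Box$

\begin{pro}\label{haupt}
Suppose $f$ is not injective on $0<|q|<1$. Then $f$ is a Hauptmodul for a discrete group containing $\Gamma_0(N)\cap\Gamma_1(K)$, for some multiple $N$ of $K$.
\end{pro}
Proof: Let $\Gamma\subset PSL_2(\R)$ be the group of all symmetries of $f$. It is closed and its orbits are discrete, so it is discrete. It contains $T:\tau\mapsto\tau+1$. By Proposition \ref{mobius}, the components are exactly the graphs of the elements of $\Gamma$ which move $\infty$. Therefore
\begin{equation}\label{orbits}
f(\sigma)=f(\tau)\iff\sigma\in\Gamma\tau.
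\end{equation}
By (\ref{param}) and Lemma \ref{twist}, every finite point of $\Gamma\infty$ is rational.

By hypothesis $D$ is not empty. So $\Gamma$ contains a map $\gamma_0:\tau\mapsto x-\kappa/(\tau-y)$ with $x,y\in\Q$. For an integer $n\neq y-x$, the number
\[
\gamma_0T^n\gamma_0\infty=x-\kappa/(x+n-y)
\]
is rational. Hence $\kappa\in\Q$ and $\gamma_0\in PGL_2^+(\Q)$. Some power of the rational unipotent matrix $\gamma_0T\gamma_0^{-1}$ then lies in the principal congruence subgroup $\Gamma(K)$ and has lower left entry $N>0$. Note that $K\mid N$.

We claim the following. {\it Let $\gamma=\mat abcd$ and $\gamma'=\mat{a'}{b'}c{d'}$ lie in $\Gamma_1(K)$, with the same $c\neq0$. If $\gamma\in\Gamma$, then $\gamma'\in\Gamma$.} Indeed, by Dirichlet's theorem there are arbitrarily large primes $\ell$ with $\ell a\equiv a'\bmod c$. They belong to $\cP$, and they satisfy $\ell d'\equiv d\bmod c$. Since $(a/c,-d/c)\in X_{1/c^2}$, Lemma \ref{twist} gives $(a'/c,-d'/c)\in X_{1/c^2}$. This proves the claim.

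By the claim, $\Gamma$ contains $\mat10N1$, and hence $\mat10{nN}1$ for all $n\in\Z$. A second application shows that $\Gamma$ contains every element of $\Gamma_0(N)\cap\Gamma_1(K)$ with $c\neq0$. The remaining elements act as powers of $T$.

Thus $\Gamma\backslash\HH$ is a compact Riemann surface with finitely many points removed. By (\ref{orbits}), $f$ is injective on it. An injective function has no essential singularity at a puncture, so $f$ extends to a map of degree one onto the sphere. $\Box$

\section{Replicable Functions and Hauptmoduln}

\begin{thm}[Norton's conjecture]\label{norton}
A formal series $f=q^{-1}+\sum_{n\geq1}a_nq^n$ with complex coefficients is replicable if and only if one of the following holds:\\
(i) $f=q^{-1}+a_1q$;\\
(ii) all $a_n$ lie in $\Z$, and $f$ is a Hauptmodul for a discrete group containing some $\Gamma_0(N)$.
\end{thm}

By the computer enumeration in \cite{Cu2}, there are exactly 616 series of type (ii). This count is not used in any proof below. Combined with the theorem, it gives:

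\begin{cor}
The replicable series over $\C$ consist of the line of fictions and 616 other series.
\end{cor}

We obtain Theorem \ref{norton} from a more general statement.

\begin{thm}\label{general}
Let $f$ be a normalized complex series which is not a fiction. The following are equivalent:\\
(a) for some $K$, the series $f$ is $\ell$-replicable for all primes $\ell\equiv1\bmod K$;\\
(b) $f$ is a Hauptmodul for a discrete group containing some $\Gamma_1(N)$.\\
If (a) holds for a given $K$, then the $a_n$ are algebraic integers, and the group contains $\Gamma_0(N)\cap\Gamma_1(K)$ for some multiple $N$ of $K$.
\end{thm}
Proof: Proposition \ref{easy} shows that (b) implies (a). Assume (a). By Theorem \ref{integral} and Proposition \ref{haupt}, we only have to show that $f$ is not injective on $0<|q|<1$.

Some $a_n$ with $n\geq2$ is a nonzero algebraic integer. So there is an automorphism $\iota$ of $\C$ with $|\iota(a_n)|\geq1$. The series $\iota(f)$ also satisfies (a), and so it converges for $0<|q|<1$. The area theorem \cite{P} says that an injective normalized series on this punctured disc has $\sum_{n\geq1}n|a_n|^2\leq1$. Hence $\iota(f)$ is not injective, and by Proposition \ref{haupt} it is a modular function.

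In particular $\iota(f)$ is algebraic over $\C(j)$, where $j$ is the elliptic modular function. Since $j$ has rational coefficients, applying $\iota^{-1}$ gives $P(f,j)=0$ for some nonzero polynomial $P$. For a general $\tau_0$, then, $f$ takes only finitely many values on $SL_2(\Z)\tau_0$. This orbit is infinite modulo integer translations. So $f$ is not injective. $\Box$

Proof of Theorem \ref{norton}: We saw that fictions are replicable. That the series of type (ii) are replicable is the theorem of Cummins and Norton \cite{CuN}.

Conversely, let $f$ be replicable and not a fiction. By Theorem \ref{general} with $K=1$, it is a Hauptmodul for a group containing some $\Gamma_0(N)$, and its coefficients lie in the ring $\overline\Z$ of algebraic integers. It remains to show that they are rational.

Let $\ell>N$ be prime, and put $g=F_\ell(f)-T_\ell f$ with $T_\ell$ as in (\ref{hecke}). This function is $\Gamma_0(N)$-invariant and is $O(q)$. For $\ell\nmid n$, its coefficient of $q^n$ is $\ell H_{\ell,n}-\ell a_{\ell n}=0$. So $g$ is also invariant under $\tau\mapsto\tau+1/\ell$. By Shimizu's lemma \cite{S}, the matrices $\mat1t01$ and $\mat10c1$ do not generate a discrete group when $0<|tc|<1$. Hence $g$ is constant, and so $g=0$.

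Now reduce modulo $\ell\overline\Z$. We have
\[
f^\ell\equiv q^{-\ell}+\sum_{n\geq1}a_n^\ell q^{\ell n},\qquad
T_\ell f\equiv q^{-\ell}+\sum_{n\geq1}a_nq^{\ell n}.
\]
The first congruence shows that $F_\ell(z)\equiv z^\ell$, because Faber polynomials are unique over any ring. So $g=0$ gives $a_n^\ell\equiv a_n$ for all primes $\ell>N$.

Fix $n$, and let $\phi$ be an automorphism of the normal closure of $\Q(a_n)$. By Chebotarev's theorem, $\phi$ is the Frobenius element of infinitely many prime ideals. Thus $\phi(a_n)-a_n$ lies in infinitely many prime ideals, and must vanish. Hence $a_n\in\Z$. $\Box$

\subsection{Some applications}

The denominator identity of the Monster Lie algebra has the shape
\begin{equation}\label{bor}
(q_1^{-1}-q_2^{-1})\prod_{m,n\geq1}(1-q_1^mq_2^n)^{c(m,n)}=f(q_1)-f(q_2).
\end{equation}
Every normalized series $f$ satisfies exactly one such identity with complex exponents.

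\begin{cor}
The exponents $c(m,n)$ in (\ref{bor}) depend only on $mn$ and $\gcd(m,n)$ if and only if $f$ is of type (i) or (ii).
\end{cor}
Proof: Taking logarithms gives $H_{m,n}=\sum_{d\mid\gcd(m,n)}d^{-1}c(m/d,n/d)$. By this formula and its M\"obius inverse, the condition on the exponents is equivalent to replicability. $\Box$

Let $\mathfrak m$ be the degree one Moonshine cohomology of $II_{1,1}$. By section 6 of \cite{LZ} it is the Monster Lie algebra. Write $\mathfrak m_{m,n}$ for its graded pieces. Those of degrees $(0,0)$ and $\pm(1,-1)$ span a copy of $\mathfrak{gl}_2$. An automorphism which fixes this subalgebra pointwise preserves the grading.

\begin{cor}
Let $g$ be an automorphism of $\mathfrak m$ fixing $\mathfrak{gl}_2$ pointwise. Suppose that for every $d\geq1$, the trace of $g^d$ on $\mathfrak m_{m,n}$ $(m,n\geq1)$ depends only on $mn$ and $\gcd(m,n)$. Then
\[
f_g=q^{-1}+\sum_{n\geq1}{\rm tr}(g|\mathfrak m_{1,n})\,q^n
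\]
is of type (i) or (ii).
\end{cor}
Proof: Let $e$ span $\mathfrak m_{1,-1}$. Jurisich \cite{J} proved that $\bigoplus_{m,n\geq1}\mathfrak m_{m,n}$ is the free Lie algebra on the sum of the spaces
\[
({\rm ad}\,e)^{m-1}\mathfrak m_{1,m+n-1}\cong\mathfrak m_{1,m+n-1},\qquad m,n\geq1.
\]
Compute the graded trace of $g$ on its enveloping algebra, first as a tensor algebra and then by the Poincar\'e-Birkhoff-Witt theorem. Comparing with (\ref{denom}), we find that $f_g$ has
\[
H_{m,n}=\sum_{d\mid\gcd(m,n)}d^{-1}\,{\rm tr}(g^d|\mathfrak m_{m/d,n/d}).
\]
So $f_g$ is replicable. $\Box$

For elements of the Monster, the hypothesis follows from the no-ghost theorem and the conclusion is known from \cite{B}. The corollary does not assume that $g$ has finite order, or that it comes from the vertex operator algebra.

\subsection{Remarks}

1. The proof uses the relations among the $H_{m,n}$ for pairs with a common factor, as well as for coprime pairs. The coprime relations are the simplest ones, and they involve only the primitive vectors of the lattice.

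{\bf Problem:} Suppose only that $H_{m,n}=a_{mn}$ whenever $\gcd(m,n)=1$. Must $f$ be replicable?

2. Theorem \ref{norton} shows that replicability accounts for the genus zero property. It does not single out the Moonshine functions among the series of type (ii).

{\bf Problem:} Determine which series of type (ii) arise from the BRST cohomology of a vertex operator algebra or superalgebra equipped with an automorphism.

\end{document}
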